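# The sharp integrability threshold for uniqueness in local and fractional porous medium equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when distributional solutions of $\partial_tu+(-\Delta)^s(|u|^{m-1}u)=0$ on $\mathbb R^d$ are unique, for all $d\ge1$, $0<s\le1$ and $m>0$, $m\ne1$. For bounded integrable data, uniqueness in $C([0,T];L^1\cap L^p)$ holds if and only if $p\ge p_m$, where $p_m\in(\max\{1,m\},m+1)$ is an explicit exponent independent of $d$ and $s$. In particular, the boundedness hypothesis in the uniqueness theorems of Brezis–Crandall and Barbu–Röckner cannot be removed. This remains so for smooth, uniformly parabolic nonlinearities. For nonnegative solutions we show that the hypothesis can be removed, and we deduce weak uniqueness for the associated McKean–Vlasov equations without any bound on the densities. We also prove uniqueness for signed measure data when $m>1$.

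## 1. Introduction

Let $d\ge1$, $0<s\le1$, $L=(-\Delta)^s$ and $Q=(0,T)\times\mathbb R^d$. Let $\beta$ be nondecreasing with $\beta(0)=0$, and let $\mu$ be a finite signed measure. We study
$$\partial_tu+L\beta(u)=0,\qquad u(0)=\mu. \tag{1.1}$$
*Solution* always means distributional solution: $u,\beta(u)\in L^1(Q)+L^\infty(Q)$ and
$$\iint_Q\big(u\,\partial_t\varphi-\beta(u)L\varphi\big)+\int\varphi(0)\,d\mu=0\qquad\text{for all }\varphi\in C_c^\infty([0,T)\times\mathbb R^d).$$
Equivalently, $u(t)=\mu-LW(t)$ for a.e. $t$, where $W(t)=\int_0^t\beta(u)\,dr$. This is the notion of solution that Itô's formula gives for the marginals of a McKean–Vlasov process.

### Previous results

The known uniqueness theorems for solutions of arbitrary sign need an additional a priori hypothesis.

- **Bounded solutions.** Brezis and Crandall [BC] proved, for $s=1$, that two bounded solutions with integrable difference coincide. Del Teso, Endal and Jakobsen [dTEJ] extended this to Lévy operators; see also [GMP1]. Barbu and Röckner [BR] included a drift for $s>1/2$. They deduced weak uniqueness for McKean–Vlasov equations among processes with bounded densities.
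- **Energy or strong solutions.** For $\beta(u)=|u|^{m-1}u$, Oleinik's argument (see [V1, dPQRV]) applies when $u\in L^{m+1}(Q)$. For $m<1$ and $s=1$, Herrero and Pierre [HP] assume $\partial_tu\in L^1_{\rm loc}$.

More is known for nonnegative solutions. Pierre [Pi] proved uniqueness for measure data when $s=1$, among solutions bounded for positive times. Fractional versions for power nonlinearities are in [V2, GMP3]. Dahlberg and Kenig [DK] showed that nonnegative solutions are automatically continuous when $s=1$ and $\beta(u)=u^m$, $m>1$. For measure data, the works [GMP2, GMPS] prove existence for signed measures but uniqueness only for nonnegative ones.

In the negative direction, Colombo and Tione [CT] constructed infinite-energy solutions of the elliptic $p$-Laplace equation, without identifying a sharp threshold. Lü [Lü] obtained non-uniqueness for nonlinear Fokker–Planck equations by constructing rough drifts. I know of no earlier example of non-uniqueness for integrable solutions of (1.1).

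### Results

For $m>0$, $m\neq1$, let $p_m$ be the unique root in $(\max\{1,m\},\,m+1)$ of
$$\Big(\frac{p-1}{p-m}\Big)^{m-1}=\Big(\frac{p}{m+1-p}\Big)^{m+1}. \tag{1.2}$$
On this interval the left side decreases from $+\infty$ and the right side increases to $+\infty$. For example, $p_2\approx2.090$ and $p_{1/2}\approx1.045$. Let $S(t)$ denote the standard $L^1$ semigroup of the equation, recalled below.

**Theorem 1 (sharp threshold).** *Let $\beta(r)=|r|^{m-1}r$ with $m>0$, $m\ne1$.*

*(a) Every solution $u\in L^{p_m}(Q)$ with datum $u_0\in L^1(\mathbb R^d)$ equals $S(\cdot)u_0$.*

*(b) If $\max\{1,m\}\le p<p_m$, then every $u_0\in L^1\cap L^\infty$ is the datum of infinitely many solutions in $C([0,T];L^1\cap L^p)$. If $s=1$ and $u_0=0$, they can be taken compactly supported in $Q$.*

Thus, for $u_0\in L^1\cap L^\infty$ and $p\ge\max\{1,m\}$, **uniqueness in $C([0,T];L^1\cap L^p)$ holds if and only if $p\ge p_m$.** To my knowledge, both parts are new even for $\partial_tu=\partial_x^2(|u|u)$.

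Non-uniqueness does not come from degeneracy of the equation.

**Theorem 2.** *For each $p\in[1,2)$ there is an odd $\beta\in C^\infty(\mathbb R)$ with $0<\inf\beta'\le\sup\beta'<\infty$ such that (1.1) with $\mu=0$ has infinitely many solutions in $C([0,T];L^1\cap L^p)$. For any $\beta$ with such bounds on $\beta'$, solutions in $L^2(Q)$ are unique.*

For nonnegative solutions there is no threshold.

**Theorem 3.** *Let $\beta:[0,\infty)\to[0,\infty)$ be nondecreasing with $\beta(0)=0$, and let $\mu\ge0$ be a finite measure. Assume that either*

*(i) $\liminf_{r\to\infty}\beta(r)/r>0$, or*

*(ii) $\mu$ has a bounded density.*

*Then (1.1) has at most one solution $u\ge0$ with $u,\beta(u)\in L^1(Q)$.*

Let $\xi$ be the Lévy process with generator $-L$, and consider
$$dX_t=\mathsf a(t,X_{t-})^{\frac1{2s}}\,d\xi_t,\qquad \mathsf a=\frac{\beta(u)}u\mathbf 1_{\{u>0\}},\qquad X_0\sim\mu,\qquad X_t\sim u(t,x)\,dx\ \text{ for a.e. }t. \tag{1.3}$$

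**Corollary 4.** *Under the hypotheses of Theorem 3, with $\mu$ a probability measure, any two weak solutions of (1.3) with $\mathbb E\int_0^T\mathsf a(t,X_t)\,dt<\infty$ have the same law on path space.*

**Theorem 5 (signed measures).** *Let $\beta(r)=|r|^{m-1}r$ with $m>1$. For each finite signed measure $\mu$, there is at most one solution $u\in L^\infty(0,T;L^1)$ that belongs to $L^{p_m}((\tau,T)\times\mathbb R^d)$ for all $\tau>0$.*

All these results concern the equation without drift.

### Method

We regard (1.1) as the constraint that the pair $(\mu-LW,\partial_tW)$ lie on the graph of $\beta$.

Non-uniqueness comes from convex integration with Faraco's staircase laminates [Fa, AFS]. For powers, the staircase is the one used by Colombo and Tione [CT]. Here it is realized by alternating oscillations in space and in time.

For uniqueness we solve two successive obstacle problems. They replace an unbounded approximate solution by a bounded one, without increasing the integral of a special function $F$. We build $F$ by integrating elementary functions over scales, as in Burkholder's method [Os]. The contact-set argument is of Alexandrov–Bakelman–Pucci type, and related ideas for gradients appear in [Šv, FS].

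Section 6 uses the time shift from [Pi] and the conditioning argument of Stroock and Varadhan, in the form used in [RR].

### Conventions and standard facts

A subscript $\varepsilon$ denotes convolution in $x$ with a standard nonnegative mollifier. The semigroup $P_t=e^{-tL}$ has an even, bounded, continuous, strictly positive kernel $q_t$ of mass one. The operator $L:W^{2,r}\to L^r$ is bounded for $1\le r\le\infty$.

For $\beta(r)=|r|^{m-1}r$ there is a strongly continuous semigroup $S(t)$ of odd, order-preserving contractions on $L^1(\mathbb R^d)$ with the following properties. See [V1, Pi] for $s=1$, and [dPQRV] and [V2, §4] for $s<1$.

- **(S1)** If $f\in L^1\cap L^\infty$, then $S(\cdot)f$ is a solution and $\|S(t)f\|_\infty\le\|f\|_\infty$.
- **(S2)** If $m>1$, then $\|S(t)f\|_\infty\le Ct^{-\alpha}\|f\|_1^{2s\alpha/d}$, where $\alpha=d/(d(m-1)+2s)$.
- **(S3)** If $m>1$ and $\nu\ge0$ is a finite measure, then every sequence $\varepsilon\to0$ has a subsequence along which $S(\cdot)\nu_\varepsilon$ converges a.e. to a solution with datum $\nu$.

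Property (S3) is used only for Theorem 5. We also note that
$$f\mapsto\beta(S(\cdot)f)\ \text{ is continuous from }L^1(\mathbb R^d)\text{ to }L^{\max\{1,1/m\}}(Q). \tag{1.4}$$
For $m<1$ this follows from $|\beta(a)-\beta(b)|\le2|a-b|^m$. For $m>1$ it follows from (S2), since $\alpha(m-1)<1$.

## 2. The special function

In Sections 2–4, $\beta(r)=|r|^{m-1}r$ and $p=p_m$. Define $\kappa$ by the first formula below. Equation (1.2) is then exactly the second:
$$\kappa=\frac{(p-1)(m+1-p)}{p(p-m)},\qquad \kappa^m=\frac{p(p-1)}{(p-m)(m+1-p)}. \tag{2.1}$$
These formulas give $\frac1{1+\kappa}=\frac{p(p-m)}{2p-m-1}$ and $\frac{m\kappa^m}{1+\kappa^m}=\frac{p(p-1)}{2p-m-1}$. Hence
$$\frac1{1+\kappa}+\frac{m\kappa^m}{1+\kappa^m}=p_m. \tag{2.2}$$

Let $K=\{(g,\gamma):\gamma=\beta(g)\}$ and $\Omega=\{(g,\gamma):\gamma\ge\beta(g)\}$. For $a>0$, with $A=(\kappa a)^m$, put
$$G_a(g,\gamma)=(g+a)^+(A-\gamma)^+-aA-Ag+a\gamma .$$
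Define
$$F=\int_0^\infty G_a\,a^{p-m-2}\,da\ \text{ on }\Omega,\qquad F=0\ \text{ outside }\Omega. \tag{2.3}$$

Let $\rho(g,\gamma)=\max\{g^-,(\gamma^+)^{1/m}/\kappa\}$. On $\Omega$ we have $-\rho\le g\le\kappa\rho$ and $-\rho^m\le\gamma\le(\kappa\rho)^m$. For $a\ge\rho$ we have $G_a=-g\gamma$, while for $a\le\rho$ the product term in $G_a$ vanishes. Since $\max\{1,m\}<p<m+1$, it follows that $\int_0^\infty|G_a|a^{p-m-2}da\le C\rho^p$ on $\Omega$, and
$$F=-\frac{\kappa^m\rho^p}{p}-\frac{\kappa^mg\rho^{p-1}}{p-1}+\frac{\gamma\rho^{p-m}}{p-m}-\frac{g\gamma\rho^{p-m-1}}{m+1-p}\qquad\text{on }\Omega\setminus\{0\}. \tag{2.4}$$

**Lemma 2.1.** *The function $F$ is continuous on $\mathbb R^2$, vanishes on $K$, is nonincreasing in $g$, and is nondecreasing in $\gamma$. Moreover,*
$$0\le F\le C(|g|^p+|\gamma|^{p/m})\ \text{ on }\mathbb R^2,\qquad(\gamma-\beta(g))^{p/m}\le CF\ \text{ on }\Omega .$$

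*Proof.* We have $F(\lambda g,\lambda^m\gamma)=\lambda^pF(g,\gamma)$ for $\lambda>0$. The set $\Omega\cap\{\rho=1\}$ consists of the vertical segment from $(-1,-1)$ to $(-1,\kappa^m)$ and the horizontal segment from there to $(\kappa,\kappa^m)$. By (2.4), $F$ is affine on each segment. By (2.1),
$$F(-1,-1)=\frac{\kappa^m}{p(p-1)}-\frac1{(p-m)(m+1-p)}=0,$$
$$F(\kappa,\kappa^m)=m\kappa^m\Big(\frac1{p(p-m)}-\frac{\kappa}{(p-1)(m+1-p)}\Big)=0 .$$
The slope along the vertical segment is $\frac1{p-m}+\frac1{m+1-p}>0$. So on each segment $F$ is a positive multiple of the distance to the endpoint on $K$. In particular $\gamma-\beta(g)\le CF$ on both segments.

Homogeneity and $p/m>1$ now give all assertions except monotonicity. Each $G_a$ is convex in each variable separately. So along a horizontal or vertical half-line in $\Omega$ issuing from $K$, the function $F$ is convex, nonnegative, and zero at the initial point. It is therefore nondecreasing along that half-line. ∎

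## 3. Two obstacle problems

We work in a discrete model, where contact-set arguments hold pointwise. Fix a ball $E$, a number $\delta>0$, a step $h=T/N$, and a bounded Borel function $f\in L^1(\mathbb R^d)$. With $j(x,y)=\delta^{-1}q_\delta(x-y)>0$, set
$$\mathcal L\varphi(x)=\int_Ej(x,y)(\varphi(x)-\varphi(y))\,dy,\qquad \mathcal E(\varphi)=\int_E\varphi\,\mathcal L\varphi=\frac12\iint_{E\times E}j(x,y)(\varphi(x)-\varphi(y))^2 .$$
Then $\int_E\mathcal L\varphi=0$ and $\mathcal E(\varphi^-)\le-\int_E\varphi^-\mathcal L\varphi$.

A *grid function* is a sequence $Z=(Z^0,\dots,Z^N)$ of bounded Borel functions on $E$. Put
$$g_Z^n=f-\mathcal LZ^n,\qquad\gamma_Z^n=\frac{Z^n-Z^{n-1}}h,\qquad DZ=(g_Z,\gamma_Z),\qquad\langle\varphi\rangle=h\sum_{n=1}^N\int_E\varphi^n .$$
We use two elementary facts. First, if $Z\le X$ and $Z^n(x)=X^n(x)$ for some $n\ge1$, then
$$g_Z^n(x)\le g_X^n(x),\qquad\gamma_Z^n(x)\ge\gamma_X^n(x). \tag{3.1}$$
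Second, with the convex functional $J(\varphi)=\frac12\mathcal E(\varphi)-\int_Ef\varphi$,
$$-\langle g_Z\gamma_Z\rangle=J(Z^N)-J(Z^0)+\frac{h^2}2\sum_{n=1}^N\mathcal E(\gamma_Z^n). \tag{3.2}$$

**Lemma 3.1 (truncation).** *Let $a>\sup|f|$ and $A\ge0$. Given a grid function $X$ and a bounded Borel function $Z^0\le X^0$, there is a grid function $Z$ starting from $Z^0$ with*
$$\min\{X^n-Z^n,\ g_Z^n+a,\ A-\gamma_Z^n\}=0\qquad(1\le n\le N).$$
*For all $b\le a$ and $B\le A$ it satisfies*
$$(g_Z+b)^+(B-\gamma_Z)^+\le(g_X+b)^+(B-\gamma_X)^+ . \tag{3.3}$$

We call $Z$ an $(a,A)$-truncation of $X$.

*Proof.* Given $Z^{n-1}$, put $\psi=\min\{X^n,Z^{n-1}+hA\}$ and
$$R\varphi(x)=\frac{f(x)+a+\int_Ej(x,y)\varphi(y)\,dy}{\int_Ej(x,y)\,dy}.$$
The map $\varphi\mapsto\min\{\psi,R\varphi\}$ preserves order. Its iterates starting from $\psi$ decrease and stay above $\inf\psi$. Their limit $Z^n$ is a fixed point. Since $g_Z^n+a$ has the sign of $RZ^n-Z^n$, the required equation holds.

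Where $Z=X$, (3.3) follows from (3.1). Elsewhere $g_Z=-a$ or $\gamma_Z=A$, so the left side of (3.3) vanishes. ∎

The next proposition is the main step of the uniqueness proof.

**Proposition 3.2.** *Let $\min\{\Lambda,\kappa\Lambda\}>\sup|f|$, and let $W$ be a grid function with $W^0\le0$. There is a grid function $Y$ with $Y^0=0$ such that:*

1. *$DY\in\Omega\cap\{\rho\le\Lambda\}$ a.e.;*
2. *$Y\ge W$ wherever $\rho(DY)<\Lambda$;*
3. *$\langle F(DY)\rangle\le\langle F(DW)\rangle+Ch$, with $C$ independent of $h$ and $W$.*

*Proof.* **Step 1: a supersolution above $W$.** We construct $X\ge W$ with $X^0=0$, $DX\in\Omega$, and $DX\in K$ wherever $X>W$.

Given $X^{n-1}$, let $R\varphi(x)$ be the unique real number $r$ with
$$\frac{r-X^{n-1}(x)}h=\beta\Big(f(x)-\int_Ej(x,y)(r-\varphi(y))\,dy\Big).$$
The map $R$ preserves order and bounded pointwise convergence, and $Rc\le c$ for large constants $c$. So the iterates of $\varphi\mapsto\max\{W^n,R\varphi\}$ starting from $W^n$ increase to a bounded fixed point $X^n$. It has the required properties.

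Where $X>W$ we have $F(DX)=0$. Where $X=W$, (3.1) and the monotonicity of $F$ give $F(DX)\le F(DW)$. Thus
$$\langle F(DX)\rangle\le\langle F(DW)\rangle. \tag{3.4}$$

**Step 2: truncation stays in $\Omega$.** Let $Y$ be a $(\Lambda,(\kappa\Lambda)^m)$-truncation of $X$ with $Y^0=0$. Write $(g,\gamma)=DY$. Then $\rho(DY)\le\Lambda$, and assertion 2 holds. By (3.1), $DY\in\Omega$ on the contact set $\{Y=X\}$. Off that set, $g=-\Lambda$ or $\gamma=(\kappa\Lambda)^m$. So assertion 1 follows once we show
$$g\le\kappa\Lambda,\qquad\gamma\ge-\Lambda^m\quad\text{a.e.}$$
Both inequalities hold on the contact set. We shall use that $g^0=f$ and $g^n-g^{n-1}=-h\mathcal L\gamma^n$.

Suppose that $g^{n-1}\le\kappa\Lambda$ but $g^n(x)>\kappa\Lambda$. Then $x$ is not a contact point, so $\gamma^n(x)=(\kappa\Lambda)^m=\max\gamma^n$. Hence $\mathcal L\gamma^n(x)\ge0$ and $g^n(x)\le g^{n-1}(x)$, a contradiction. By induction, $g\le\kappa\Lambda$.

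Next let $\psi=(\gamma^n+\Lambda^m)^-$. Where $\psi>0$ we must have $g^n=-\Lambda\le g^{n-1}$, and hence $\mathcal L\gamma^n\ge0$. Therefore $\mathcal E(\psi)\le-\int\psi\,\mathcal L\gamma^n\le0$. Since $j>0$, $\psi$ is a.e. constant. If this constant were positive, then $g^n=-\Lambda$ a.e., contradicting $\int_Eg^n=\int_Ef>-\Lambda|E|$. So $\psi=0$ a.e.

**Step 3: truncation does not increase $\langle F\rangle$, up to $O(h)$.** Let $I=\int_E(X^N-Y^N)\ge0$. For any grid function $Z$ with $Z^0=0$,
$$\langle g_X-g_Z\rangle=0,\qquad\langle\gamma_X-\gamma_Z\rangle=\int_E(X^N-Z^N).$$
For $a\le\Lambda$, (3.3) therefore gives
$$\langle G_a(DX)\rangle-\langle G_a(DY)\rangle\ge aI. \tag{3.5}$$

For $a>\Lambda$, let $Z$ be an $(a,(\kappa a)^m)$-truncation of $X$ with $Z^0=0$. Then $G_a(DZ)=-g_Z\gamma_Z$ and $G_a(DY)=-g\gamma$. Since $\gamma$ is bounded independently of $h$, we have $h^2\sum_n\mathcal E(\gamma^n)\le Ch$. Using (3.3), (3.2) and the convexity of $J$, we obtain
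$$\begin{aligned}
\langle G_a(DX)\rangle-\langle G_a(DY)\rangle
&\ge a\int(X^N-Z^N)+J(Z^N)-J(Y^N)-Ch\\
&\ge a\int(X^N-Z^N)-\int g^N(Z^N-Y^N)-Ch\\
&=\int(a+g^N)(X^N-Z^N)-\int g^N(X^N-Y^N)-Ch\\
&\ge-\kappa\Lambda I-Ch .
\end{aligned}\tag{3.6}$$
The last line uses $-\Lambda\le g^N\le\kappa\Lambda$. The constant $C$ does not depend on $a$.

Integrate (3.5) and (3.6) against $a^{p-m-2}da$. Since $DX,DY\in\Omega$ a.e., (2.3) gives
$$\langle F(DX)\rangle-\langle F(DY)\rangle\ge\Lambda^{p-m}\Big(\frac1{p-m}-\frac\kappa{m+1-p}\Big)I-Ch .$$
By (2.1), the bracket equals $\frac1{p(p-m)}>0$. Together with (3.4), this proves assertion 3. ∎

**Passage to the continuum.** Identify a sequence $(\varphi^n)$ with the function on $Q$ that equals $\varphi^n$ on $((n-1)h,nh]\times E$ and vanishes for $x\notin E$. Let $W\in C_c^\infty([0,T]\times\mathbb R^d)$, and take the samples $W^n=W(nh)|_E$. For every $1\le r<\infty$,
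$$DW\to(f-LW,\partial_tW)\ \text{ in }L^r(Q)\qquad\text{as }h\to0,\text{ then }E\uparrow\mathbb R^d,\text{ then }\delta\to0. \tag{3.7}$$
Indeed, the first two limits replace $\mathcal LW$ by $\delta^{-1}(W-P_\delta W)=\delta^{-1}\int_0^\delta P_\tau LW\,d\tau$.

## 4. Proof of Theorem 1(a)

**Lemma 4.1.** *Let $1<r_1,r_2<\infty$, $w\in L^{r_2}(Q)$ and $W(t)=\int_0^tw$. Assume $LW\in L^{r_1}(Q)$. Then there are $W_k\in C_c^\infty([0,T]\times\mathbb R^d)$ with $W_k(0)=0$, $LW_k\to LW$ in $L^{r_1}(Q)$, and $\partial_tW_k\to w$ in $L^{r_2}(Q)$.*

*Proof.* Let $\chi\in C_c^\infty(\mathbb R^d)$ be even and equal to $1$ near $0$. Let $\psi_k$ be the kernel of the Fourier multiplier $\chi(\cdot/k)-\chi(k\,\cdot)$. Convolution with $\psi_k$ tends strongly to the identity on $L^r$ for $1<r<\infty$. Also $\psi_k=L\zeta_k$ with $\zeta_k$ a Schwartz function, so $\psi_k*W=\zeta_k*LW$.

Extend $W$ by zero for $t<0$, and convolve $\psi_k*W$ in time with a mollifier supported in $(0,1/k)$. The resulting functions vanish at $t=0$ and have the required convergence. They and all their derivatives lie in $L^{r_1}\cap L^{r_2}(Q)$. Multiplying by $\chi(x/R_k)$, with $R_k$ large enough, completes the proof. ∎

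Let $u\in L^p(Q)$ be a solution with datum $u_0\in L^1$, and let $W(t)=\int_0^t\beta(u)$.

**Step 1: reduction to a bounded datum.** For $\ell>0$, put
$$\nu=(u_0-\ell)^+,\qquad\nu'=(u_0+\ell)^-,\qquad\zeta=\int_0^1P_r\nu\,dr\ge0,\qquad f=u_0-\nu+\nu'+P_1\nu .$$
Then $f\in L^1\cap L^\infty$. Since $L\zeta=\nu-P_1\nu$, we have $f-L(W-\zeta)=u+\nu'$. Let $v=S(\cdot)f$ and $V(t)=\int_0^t\beta(v)$. We shall prove that
$$W-\zeta\le V\quad\text{a.e.} \tag{4.1}$$

This suffices. As $\ell\to\infty$, we have $\zeta\to0$ and $f\to u_0$ in $L^1$. So (1.4) gives $W(t)\le\int_0^t\beta(S(r)u_0)\,dr$. The same argument applied to $-u$ gives the reverse inequality. Differentiating in $t$ yields $u=S(\cdot)u_0$.

**Step 2: approximation.** By Lemma 2.1,
$$\iint_QF\big(f-L(W_\varepsilon-\zeta_\varepsilon),\partial_tW_\varepsilon\big)\le\iint_QF\big(u_\varepsilon+f-f_\varepsilon,\beta(u)_\varepsilon\big)\longrightarrow\iint_QF(u,\beta(u))=0 .$$
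The convergence holds because $(u,\beta(u))\in L^p\times L^{p/m}$.

For fixed $\varepsilon$, apply Lemma 4.1 to $W_\varepsilon$ with $(r_1,r_2)=(p,p/m)$, and multiply $\zeta_\varepsilon\in W^{2,p}$ by a nonnegative cutoff. A diagonal choice gives $W_k\in C_c^\infty([0,T]\times\mathbb R^d)$ with
$$W_k(0)\le0,\qquad W_k\to W-\zeta\ \text{ a.e.},\qquad\iint_QF(f-LW_k,\partial_tW_k)\to0 .$$
Lemma 4.1 also gives smooth, compactly supported $V_k$ with $V_k(0)=0$ and
$$(f-LV_k,\partial_tV_k)\to(v,\beta(v))\quad\text{in }L^{m+1}\times L^{(m+1)/m}.$$

Fix $\Lambda$ with $\min\{\Lambda,\kappa\Lambda\}>\sup|f|$. For each $k$, choose $\delta$ small, then $E$ large, then $h$ small, and pass to samples. By (3.7), this can be done so that the convergences above persist, the balls exhaust $\mathbb R^d$, and both $h$ and the error $Ch$ in Proposition 3.2 tend to zero.

Let $Y_k$ be given by Proposition 3.2 applied to $W_k$. Write $(g_k,\gamma_k)=DY_k$ and $(v_k,\omega_k)=DV_k$.

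**Step 3: the limit.** The pairs $(g_k,\gamma_k)$ lie in $\Omega$, are uniformly bounded, and satisfy $\iint F(g_k,\gamma_k)\to0$. By Lemma 2.1, $\gamma_k-\beta(g_k)\to0$ in $L^{p/m}$. By boundedness, the same holds in $L^{(m+1)/m}$. Thus
$$\gamma_k-\omega_k=\beta(g_k)-\beta(v)+e_k,\qquad e_k\to0\ \text{ in }L^{(m+1)/m}.$$
Identity (3.2), applied to $Y_k-V_k$ with $f=0$, gives
$$\iint_Q(g_k-v_k)\big(\beta(g_k)-\beta(v)+e_k\big)\le0 .$$
By Hölder's inequality, $\|g_k\|_{m+1}^{m+1}\le C(1+\|g_k\|_{m+1}+\|g_k\|_{m+1}^m)$. So $g_k$ is bounded in $L^{m+1}$, and consequently
$$\iint_Q(g_k-v)(\beta(g_k)-\beta(v))\to0 .$$
Along a subsequence, $(g_k,\gamma_k)\to(v,\beta(v))$ a.e. Integrating $\gamma_k$ in time gives $Y_k\to V$ a.e.

By (S1), $\rho(v,\beta(v))<\Lambda$. So at a.e. point we have $\rho(g_k,\gamma_k)<\Lambda$ for large $k$, and then $W_k\le Y_k$ at that point. Letting $k\to\infty$ proves (4.1). ∎

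## 5. Non-uniqueness: proofs of Theorems 1(b) and 2

### The staircase

We treat two cases together.

**Case P.** Here $\beta(r)=|r|^{m-1}r$, $\max\{1,m\}\le p<p_m$, and $\kappa$ is the constant of Section 2, defined using $p_m$. The number $M>1$ will be close to $1$. The index $k$ ranges over $\mathbb Z$.

**Case U.** Here $1\le p<2$, $\kappa=2$, $M>2$ will be large, and $k\ge0$. Choose a smooth odd $\beta$ with $\beta'>0$ and
$$\beta(2)=2,\qquad\beta(M)=3,\qquad\beta(Mr)=M\beta(r)\quad(r\ge1).$$
This is possible because the prescribed values $2,3,2M$ at the points $2,M,2M$ are increasing. For $r\ge1$, $\beta'$ is periodic in $\log r$. So $\beta'$ lies between two positive constants.

A *laminate* with barycentre $X\in\mathbb R^2$ is a probability measure obtained from $\delta_X$ by finitely many *splittings*. A splitting replaces one atom by two atoms on a horizontal or vertical line, preserving mass and barycentre.

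Let $a_k=M^k$, $c_k=\kappa M^k$ and $X_k=(-a_k,\beta(c_k))$. One step of the staircase consists of two splittings:

1. Split $X_k$ horizontally into $(c_k,\beta(c_k))$ and $(-a_{k+1},\beta(c_k))$.
2. Split the latter point vertically into $(-a_{k+1},\beta(-a_{k+1}))$ and $X_{k+1}$.

All the mass lands on the graph of $\beta$, except for a fraction
$$\theta=\frac{a_k+c_k}{a_{k+1}+c_k}\cdot\frac{\beta(c_k)+\beta(a_{k+1})}{\beta(c_{k+1})+\beta(a_{k+1})}$$
which lands at $X_{k+1}$.

In case P,
$$\theta=\frac{1+\kappa}{M+\kappa}\cdot\frac{1+\kappa^mM^{-m}}{1+\kappa^m}.$$
At $M=1$ this equals $1$ and, by (2.2), has derivative $-p_m$. In case U, $\theta=\frac3{M+2}\cdot\frac5{2M+3}\le8M^{-2}$. In both cases we can therefore fix $M$ so that
$$\theta M^p<1. \tag{5.1}$$

Put $\Theta(r)=|r|+|r|^p$ and $b(u,y)=|u-y|(1+|u|^{p-1}+|y|^{p-1})$.

**Lemma 5.1.** *There is a constant $C$ such that, for all $u,y\in\mathbb R$ and $\eta>0$, some laminate $\sum_i\lambda_i\delta_{(u_i,\beta(y_i))}$ with barycentre $(u,\beta(y))$ satisfies*
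$$\sum_i\lambda_i\Theta(u_i-y_i)\le\eta,\qquad\sum_i\lambda_i\Theta(u_i-u)\le Cb(u,y).$$

*Proof.* If $y=u$, take the Dirac mass. Since $\beta$ is odd, we may otherwise assume $y>u$. Let $r=\max\{|u|,|y|\}$ in case P and $r=\max\{|u|,|y|,1\}$ in case U. Take the least $k$ with $\min\{a_k,c_k\}\ge2r$. Then $a_k$ and $c_k$ are comparable to $r$.

Split $(u,\beta(y))$ vertically into $(u,\beta(u))$ and $(u,\beta(c_k))$. The first atom contributes to neither sum. The second has mass
$$\pi=\frac{\beta(y)-\beta(u)}{\beta(c_k)-\beta(u)}\le C\,\frac{y-u}r .$$
Split it horizontally into $(c_k,\beta(c_k))$ and $X_k$. Then perform $n$ steps of the staircase.

The first sum is at most $C\pi\Theta(r)(\theta M^p)^n$, which is at most $\eta$ for large $n$. By (5.1), the second sum is at most $C\pi\Theta(r)\sum_{i\ge0}(\theta M^p)^i\le Cb(u,y)$. ∎

### Realizing laminates at every time

A *cell* is a bounded open set $U\subset\mathbb R\times\mathbb R^d$ whose boundary lies in finitely many hyperplanes, none of the form $\{t=\text{const}\}$. Write $U_t=\{x:(t,x)\in U\}$. Cells have two properties.

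- **(C1)** There are $\chi\in C_c^\infty(U;[0,1])$ for which $\sup_t|\{x\in U_t:\chi(t,x)\ne1\}|$ is arbitrarily small.
- **(C2)** For bounded, measurable, $1$-periodic $\varphi$, we have $\int_{U_t}\varphi(kx_1+c)\,dx\to|U_t|\int_0^1\varphi$ as $k\to\infty$, uniformly in $t$ and $c$.

Property (C1) holds because the $\delta$-neighbourhood of $\partial U$ has slices of measure $O(\delta)$, uniformly in $t$. Property (C2) holds because almost every line in the $x_1$-direction meets $U_t$ in a bounded number of intervals.

For a pair of functions $Z=(z,w)$, put
$$[Z]=\sup_t\int\big(\Theta(z)+\Theta(\beta^{-1}(w))\big)\,dx .$$
Then $[Z+Z']\le C([Z]+[Z'])$.

**Lemma 5.2.** *Let $\sum_i\lambda_i\delta_{Y_i}$ be a laminate with barycentre $X$, let $U$ be a cell, and let $\eta>0$. There are $\Phi\in C_c^\infty(U)$ with $|\Phi|\le\eta$, and disjoint cells $U_i\subset U$ that cover every slice of $U$ up to a null set, such that*
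$$\sup_t\big||(U_i)_t|-\lambda_i|U_t|\big|\le\eta,\qquad\Big[X\mathbf 1_U+(-L\Phi,\partial_t\Phi)-\sum_iY_i\mathbf 1_{U_i}\Big]\le\eta .$$

*Proof.* It suffices to treat one splitting. Further splittings are then performed inside the cells already obtained, and the finitely many errors can each be made arbitrarily small.

So let $X=\lambda Y_1+(1-\lambda)Y_2$ and $Y_1-Y_2=\ell e$, where $e=(1,0)$ or $e=(0,1)$. Let $\varphi$ be the $1$-periodic function equal to $(1-\lambda)\ell$ on $(0,\lambda)$ and to $-\lambda\ell$ on $(\lambda,1)$. Define
$$\vartheta_k=kx_1\ \text{ if }e=(1,0),\qquad\vartheta_k=kx_1+k^3t\ \text{ if }e=(0,1).$$
The sets $U_1=U\cap\{\vartheta_k\in(0,\lambda)+\mathbb Z\}$ and $U_2=U\cap\{\vartheta_k\in(\lambda,1)+\mathbb Z\}$ are cells, and $X+\varphi(\vartheta_k)e=Y_i$ on $U_i$. By (C2), their slices have the required measures for large $k$.

By (C1) and (C2), we can choose $\chi\in C_c^\infty(U)$ and a Fejér mean $\tilde\varphi$ of $\varphi$ so that
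$$\limsup_{k\to\infty}\big[(\chi\tilde\varphi(\vartheta_k)-\mathbf 1_U\varphi(\vartheta_k))e\big]$$
is as small as we wish. Here $\tilde\varphi$ is a trigonometric polynomial of mean zero. It remains to find $\Phi_k\in C_c^\infty(U)$, tending uniformly to zero, with
$$\big[(-L\Phi_k,\partial_t\Phi_k)-\chi\tilde\varphi(\vartheta_k)e\big]\to0 .$$

*Vertical splitting.* Take a periodic $H$ with $H'=\tilde\varphi$, and let $\Phi_k=k^{-3}\chi H(\vartheta_k)$. Then $\partial_t\Phi_k=\chi\tilde\varphi(\vartheta_k)+O(k^{-3})$, with support in $U$. Also $\sup_t\|L\Phi_k(t)\|_r=O(k^{-1})$ for every $r\ge1$.

*Horizontal splitting.* Take a trigonometric polynomial $H$ with $(-\partial^2)^sH=-\tilde\varphi$, and let $\Phi_k=k^{-2s}\chi H(kx_1)$. Then $\partial_t\Phi_k=O(k^{-2s})$, with support in $U$. The product rule for $L$ gives
$$-L\Phi_k=\chi\tilde\varphi(kx_1)-k^{-2s}H(kx_1)L\chi+k^{-2s}B_k .$$
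If $s=1$, then $B_k=2kH'(kx_1)\partial_1\chi=O(k)$. If $s<1$, then
$$B_k(t,x)=c_{d,s}\int\frac{(\chi(t,x)-\chi(t,x+z))\,(H(kx_1)-H(kx_1+kz_1))}{|z|^{d+2s}}\,dz .$$
Minkowski's inequality and rescaling give, for every $r\ge1$,
$$k^{-2s}\sup_t\|B_k(t)\|_r\le C\int\frac{\min\{1,|z|/k\}\,\min\{1,|z|\}}{|z|^{d+2s}}\,dz\to0 .$$
This proves the lemma. ∎

### The iteration

Let $O=I\times B$, where $I\subset(0,T)$ is an open interval. Take $B=\mathbb R^d$ if $s<1$, and let $B$ be any ball if $s=1$.

**Proposition 5.3.** *In either case P or case U, let $v\in C([0,T];L^1\cap L^p)$ be a solution. Let $\Phi_0\in C_c^\infty(O)$ and $\eta_0>0$. Then there is a solution $u\in C([0,T];L^1\cap L^p)$ with the same datum, equal to $v$ outside $O$, such that*
$$\Big|\int_0^t(\beta(u)-\beta(v))\,dr-\Phi_0\Big|\le\eta_0\quad\text{a.e. in }Q.$$

*Proof.* Write $\|z\|_*=\sup_{t\in[0,T]}(\|z(t)\|_1+\|z(t)\|_p)$. For $\Phi\in C_c^\infty(O)$, put
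$$u_\Phi=v-L\Phi,\qquad y_\Phi=\beta^{-1}(\beta(v)+\partial_t\Phi),\qquad\mathcal D(\Phi)=\sup_t\int b(u_\Phi,y_\Phi)\,dx .$$
Both $u_\Phi$ and $y_\Phi$ belong to $C([0,T];L^1\cap L^p)$ and equal $v$ outside $O$. They satisfy $\partial_tu_\Phi+L\beta(y_\Phi)=0$.

*Claim.* Given $\Phi$ and $\eta>0$, there is $\Psi\in C_c^\infty(O)$ with
$$|\Psi|\le\eta,\qquad\mathcal D(\Phi+\Psi)\le\eta,\qquad\sup_t\int\Theta(L\Psi)\,dx\le C\mathcal D(\Phi)+\eta,$$
where $C$ is independent of $\Phi$ and $\eta$.

To prove the claim, we use that for each $\delta>0$ there is $C_\delta$ with
$$|\beta^{-1}(\beta(y)+\beta(z))-y|+|\beta^{-1}(\beta(y+z)-\beta(y))|\le\delta|y|+C_\delta|z|. \tag{5.2}$$
In case U this follows from the Lipschitz bounds on $\beta$ and $\beta^{-1}$. In case P it holds because the left side is continuous, is homogeneous of degree one, and vanishes when $z=0$.

In the norm $\|\cdot\|_*$, approximate $u_\Phi$ by a function in $C_c(\mathbb R^{1+d})$, and $y_\Phi-u_\Phi$ by a function in $C_c(O)$. Then freeze these functions on a fine grid of cubes with no face parallel to $\{t=0\}$. This gives step functions $\bar u,\bar y$ that are constant on finitely many disjoint cells $U_j$ and vanish elsewhere. They satisfy $\bar u=\bar y$ on every cell not contained in $O$. Below, $o(1)$ refers to a sequence of such approximations with
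$$\|\bar u-u_\Phi\|_*+\|\bar y-y_\Phi\|_*\to0 .$$

On each $U_j$ where $\bar u\ne\bar y$, apply Lemma 5.1 and then Lemma 5.2, with sufficiently small tolerances. Let $\Psi$ be the sum of the resulting test functions. Let $(\hat u,\beta(\hat y))$ be the step function obtained from $(\bar u,\beta(\bar y))$ by assigning to each subcell the corresponding atom. Then $\sup|\Psi|=o(1)$, and
$$\|\hat u-\hat y\|_*=o(1),\qquad\sup_t\int\Theta(\hat u-\bar u)\le C\sup_t\int b(\bar u,\bar y)+o(1)=C\mathcal D(\Phi)+o(1).$$
In particular, $\hat u$ and $\hat y$ stay bounded in $\|\cdot\|_*$.

By (5.2), $[(u_\Phi,\beta(y_\Phi))-(\bar u,\beta(\bar y))]=o(1)$. Adding the errors from Lemma 5.2 gives
$$\big[(u_{\Phi+\Psi},\beta(y_{\Phi+\Psi}))-(\hat u,\beta(\hat y))\big]=o(1).$$
Using (5.2) again, together with the bound on $\hat y$, we get
$$\|u_{\Phi+\Psi}-\hat u\|_*+\|y_{\Phi+\Psi}-\hat y\|_*=o(1).$$
Hölder's inequality now gives $\mathcal D(\Phi+\Psi)=o(1)$. Also $\|L\Psi+\hat u-\bar u\|_*=o(1)$. This proves the claim.

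Starting from $\Phi_0$, define $\Phi_{k+1}=\Phi_k+\Psi_k$ by applying the claim with $\eta=2^{-k-1}\eta_0$. Then $\|L\Psi_k\|_*=O(2^{-k/p})$. So $u_{\Phi_k}$ converges in $C([0,T];L^1\cap L^p)$ to some $u$. Since $\mathcal D(\Phi_k)\to0$, the functions $y_{\Phi_k}$ have the same limit.

Hence $\beta(y_{\Phi_k})\to\beta(u)$, in $L^{p/m}(Q)$ in case P and in $L^p(Q)$ in case U. It follows that $u$ is a solution. Finally, $\int_0^t(\beta(u)-\beta(v))=\Phi_0+\sum_k\Psi_k$, which gives the stated estimate. ∎

Take $\eta_0=1/3$ and $\Phi_0=n\Phi$ for $n=1,2,\dots$, where $\sup|\Phi|=1$. The resulting solutions are pairwise distinct. With $v=S(\cdot)u_0$ in case P, this proves Theorem 1(b). With $v=0$ in case U, it proves the first assertion of Theorem 2.

For the second assertion, let $u_1,u_2\in L^2(Q)$ be solutions with the same datum. Put $z=u_1-u_2$, $w=\beta(u_1)-\beta(u_2)$ and $W=\int_0^tw$. Then $z=-LW$, so
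$$\iint_Qz_\varepsilon w_\varepsilon=-\tfrac12\|L^{1/2}W_\varepsilon(T)\|_2^2\le0. \tag{5.3}$$
Letting $\varepsilon\to0$ gives $\iint zw\le0$, and hence $z=0$. ∎

## 6. Nonnegative solutions

**Lemma 6.1.** *Let $W\in W^{1,1}(0,t;W^{d+3,1}(\mathbb R^d))$, and put $z=-LW$ and $w=\partial_tW$. For every $a>0$,*
$$a\int W^-(t)\le\int W^-(0)\big(a+\tfrac12z(0)\big)+\int_0^t\!\!\int(z+a)^+w^- .$$

*Proof.* All terms are continuous in the stated norm, so we may assume that $W$ is smooth and compactly supported. Use the model of Section 3 on $[0,t]$, with $f=0$. Let $Z$ be an $(a,0)$-truncation of the samples of $W$, starting from $Z^0=-(W^0)^-$. Since $\gamma_Z\le0$, we have $Z^N\le-(W^N)^-$. By (3.3) and (3.2),
$$\langle(g_W+a)^+\gamma_W^-\rangle\ge-\langle(g_Z+a)\gamma_Z\rangle\ge-\tfrac12\mathcal E((W^0)^-)+a\int(W^N)^--a\int(W^0)^- .$$
Now use $\mathcal E((W^0)^-)\le-\int(W^0)^-\mathcal LW^0$, and pass to the limit as in (3.7). ∎

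### Proof of Theorem 3

Let $u_1,u_2$ be two such solutions. Put $w_i=\beta(u_i)$ and $W_i(t)=\int_0^tw_i$. Call $\tau$ *good* if $u_i(\tau)=\mu-LW_i(\tau)\in L^1$ for $i=1,2$. Almost every $\tau$ is good. By continuity, $LW_i(t)\le\mu$ for all $t$.

**Step 1: a pointwise bound in case (i).** We claim that for every $\tau>0$ there is a constant $C_\tau$ with
$$W_j(T)-W_i(\tau)\le C_\tau\quad\text{a.e.},\qquad i,j\in\{1,2\}. \tag{6.1}$$
Choose $c,C>0$ with $\beta(r)\ge cr-C$. Then $(\partial_t+cL)W_{i,\varepsilon}\ge c\mu_\varepsilon-C$. Duhamel's formula gives
$$W_{i,\varepsilon}(\tau)\ge\int_0^{c\tau}P_r\mu_\varepsilon\,dr-C\tau .$$
On the other hand,
$$W_{j,\varepsilon}(T)-P_{c\tau}W_{j,\varepsilon}(T)=\int_0^{c\tau}P_rLW_{j,\varepsilon}(T)\,dr\le\int_0^{c\tau}P_r\mu_\varepsilon\,dr .$$
Subtracting gives (6.1), with $C_\tau=C\tau+\|q_{c\tau}\|_\infty\max_j\|w_j\|_{L^1(Q)}$.

**Step 2: finite energy.** For good $\tau$, the computation in (5.3) gives
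$$\int_\tau^T\!\!\int u_{i,\varepsilon}w_{i,\varepsilon}\le\int u_{i,\varepsilon}(\tau)\big(W_{i,\varepsilon}(T)-W_{i,\varepsilon}(\tau)\big).$$
In case (i), the right side is at most $C_\tau\|u_i(\tau)\|_1$. In case (ii), we may take $\tau=0$ and bound it by $\|\mu\|_\infty\|w_i\|_{L^1(Q)}$. The integrand on the left is nonnegative, so Fatou's lemma yields
$$u_i\beta(u_i)\in L^1((\tau,T)\times\mathbb R^d)\quad\text{for all }\tau>0,\text{ and also for }\tau=0\text{ in case (ii).} \tag{6.2}$$

By monotonicity, $r\beta(r')\le r\beta(r)+r'\beta(r')$ for $r,r'\ge0$. Hence, for nonnegative functions $u$ and $u'$,
$$u_\varepsilon\,\beta(u')_\varepsilon\le(u\beta(u))_\varepsilon+(u'\beta(u'))_\varepsilon. \tag{6.3}$$

**Step 3: comparison.** Fix $t<T$. In case (i), take good times $0<\sigma<\tau<T-t$. In case (ii), take $\sigma=\tau=0$. On $[0,t]$, put
$$W=W_1(\cdot+\tau)-W_2(\cdot+\sigma),\qquad z=u_1(\cdot+\tau)-u_2(\cdot+\sigma),\qquad w=\partial_tW .$$
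Then $z=-LW$. Apply Lemma 6.1 to $W_\varepsilon$, using $z_\varepsilon(0)\le u_{1,\varepsilon}(\tau)$. We have
$$(z_\varepsilon+a)^+(w_\varepsilon)^-\le\big(u_{1,\varepsilon}(\cdot+\tau)+a\big)\,w_{2,\varepsilon}(\cdot+\sigma).$$
By (6.2) and (6.3), the right side is dominated by a family that converges in $L^1$. In case (i), (6.1) gives $W^-(0)\le\min\{C_\tau,W_2(\sigma)\}$. In case (ii), $W(0)=0$. So we may let $\varepsilon\to0$. Since $w<0$ implies $z<0$, we obtain
$$\int W^-(t)\le\int W^-(0)\Big(1+\frac{u_1(\tau)}{2a}\Big)+\int_0^t\!\!\int\Big(1-\frac{|z|}a\Big)^+|w| .$$

In case (i), the first term on the right tends to zero as $\sigma\to0$, by dominated convergence. Then let $\tau\to0$, using the continuity of translations in $L^1$. In both cases we arrive at
$$\int(W_1(t)-W_2(t))^-\le\int_0^t\!\!\int\Big(1-\frac{|u_1-u_2|}a\Big)^+|\beta(u_1)-\beta(u_2)| .$$
The right side tends to zero as $a\to0$. Thus $W_1\ge W_2$. By symmetry $W_1=W_2$, and so $u_1=u_2$. ∎

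### Proof of Corollary 4

Let $X$ be such a weak solution. Then $\iint_Q\beta(u)=\mathbb E\int_0^T\mathsf a(t,X_t)\,dt<\infty$. By Itô's formula and the scaling of $\xi$, the process
$$\varphi(X_t)+\int_0^t\mathsf a(r,X_r)L\varphi(X_r)\,dr$$
is a martingale for every $\varphi\in C_c^\infty(\mathbb R^d)$. So $u$ solves (1.1). By Theorem 3, two such processes $X,\tilde X$ have the same $u$. They therefore have the same marginal $\mu-L\int_0^t\beta(u)$ at every time $t$.

Suppose that their joint laws agree at times $0<t_1<\dots<t_n=\tau<T$. For a Borel function $0\le\psi\le1$ and $t\ge\tau$, define a signed measure $z(t)$ by
$$\int\varphi\,dz(t)=\mathbb E\big[\psi(X_{t_1},\dots,X_{t_n})\varphi(X_t)\big]-\tilde{\mathbb E}\big[\psi(\tilde X_{t_1},\dots,\tilde X_{t_n})\varphi(\tilde X_t)\big].$$
Then $z(\tau)=0$, and for a.e. $t$ the measure $z(t)$ has a density with $|z|\le u$. The martingale property gives $z(t)=-L\int_\tau^t\mathsf az\,dr$, and $|\mathsf az|\le\beta(u)$.

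As in (5.3), $\int_\tau^T\!\int z_\varepsilon(\mathsf az)_\varepsilon\le0$. By (6.2) and (6.3), we may let $\varepsilon\to0$ and obtain $\int_\tau^T\!\int\mathsf az^2\le0$. Thus $\mathsf az=0$, and $z(t)=0$ for all $t\ge\tau$.

By induction, all finite-dimensional distributions at positive times agree. Right continuity of the paths completes the proof. ∎

## 7. Proof of Theorem 5

Let $u$ be such a solution. Apply Theorem 1(a) starting from almost every positive time. After modifying $u$ on a null set, we get $u(t)=S(t-\tau)u(\tau)$ for all $0<\tau<t\le T$. Since $S$ is odd and preserves order,
$$u^\pm(t)\le S(t-\tau)u^\pm(\tau).$$
Therefore, as $\tau\downarrow0$, the norms $\|u^\pm(\tau)\|_1$ increase to finite limits $c_\pm$. The functions $S(t-\tau)u^\pm(\tau)$ also increase, and converge in $L^1$ to limits $U_\pm(t)\ge u^\pm(t)$ with $\|U_\pm(t)\|_1\le c_\pm$. Hence
$$\|U_\pm(t)-u^\pm(t)\|_1\le c_\pm-\|u^\pm(t)\|_1\to0\qquad\text{as }t\to0. \tag{7.1}$$

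We have $U_\pm(t)=S(t-\tau)U_\pm(\tau)$, and $\beta(U_\pm)\in L^1(Q)$ by (S2). So $U_\pm(t)$ converge in the sense of distributions, as $t\to0$, to finite measures $\nu_\pm\ge0$, and $U_\pm$ are solutions with these data. By (7.1), $\mu=\nu_+-\nu_-$.

We claim that $\nu_0=\nu_+\wedge\nu_-$ vanishes. Apply (S3) to $\nu_0$, $\nu_+$ and $\nu_-$ along a common subsequence. This gives solutions $0\le v_0\le v_\pm$ with these data. By (S2) and Fatou's lemma, $v_\pm,\beta(v_\pm)\in L^1(Q)$. So Theorem 3 gives $v_\pm=U_\pm$. Since $u^+\wedge u^-=0$, for a.e. $t$ we have
$$\|v_0(t)\|_1\le\|U_+(t)\wedge U_-(t)\|_1\le\|U_+(t)-u^+(t)\|_1+\|U_-(t)-u^-(t)\|_1 .$$
The right side tends to zero as $t\to0$. Thus $\nu_0=0$, and $\nu_\pm=\mu^\pm$.

By Theorem 3, the functions $U_\pm$ therefore depend only on $\mu$. If $\tilde u$ is another such solution with datum $\mu$, then contractivity and (7.1) give
$$\|u(t)-\tilde u(t)\|_1\le\|u(\tau)-\tilde u(\tau)\|_1\to0\qquad\text{as }\tau\to0 .$$
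Hence $u=\tilde u$. ∎

## References

[AFS] K. Astala, D. Faraco, L. Székelyhidi Jr., *Convex integration and the $L^p$ theory of elliptic equations*, Ann. Sc. Norm. Super. Pisa (5) 7 (2008).

[BC] H. Brezis, M. G. Crandall, *Uniqueness of solutions of the initial-value problem for $u_t-\Delta\varphi(u)=0$*, J. Math. Pures Appl. 58 (1979).

[BR] V. Barbu, M. Röckner, *Nonlinear Fokker–Planck equations with fractional Laplacian and McKean–Vlasov SDEs with Lévy noise*, arXiv preprint, October 2022.

[CT] M. Colombo, R. Tione, *Non-classical solutions of the $p$-Laplace equation*, arXiv:2201.07484.

[DK] B. E. J. Dahlberg, C. E. Kenig, *Weak solutions of the porous medium equation*, Trans. Amer. Math. Soc. 336 (1993).

[dPQRV] A. de Pablo, F. Quirós, A. Rodríguez, J. L. Vázquez, *A general fractional porous medium equation*, Comm. Pure Appl. Math. 65 (2012).

[dTEJ] F. del Teso, J. Endal, E. R. Jakobsen, *Uniqueness and properties of distributional solutions of nonlocal equations of porous medium type*, arXiv:1507.04659.

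[Fa] D. Faraco, *Milton's conjecture on the regularity of solutions to isotropic equations*, Ann. Inst. H. Poincaré Anal. Non Linéaire 20 (2003).

[FS] D. Faraco, L. Székelyhidi Jr., *Tartar's conjecture and localization of the quasiconvex hull in $\mathbb R^{2\times2}$*, Acta Math. 200 (2008).

[GMP1] G. Grillo, M. Muratori, F. Punzo, *Uniqueness of very weak solutions for a fractional filtration equation*, arXiv:1905.07717.

[GMP2] G. Grillo, M. Muratori, F. Punzo, *The porous medium equation with measure data on negatively curved Riemannian manifolds*, arXiv:1507.08883.

[GMP3] G. Grillo, M. Muratori, F. Punzo, *Fractional porous media equations: existence and uniqueness of weak solutions with measure data*, Calc. Var. Partial Differential Equations 54 (2015).

[GMPS] G. Grillo, M. Muratori, T. Petitt, N. Simonov, *A porous medium equation with rough weights: sharp Widder theory*, arXiv:2506.08159.

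[HP] M. A. Herrero, M. Pierre, *The Cauchy problem for $u_t=\Delta u^m$ when $0<m<1$*, Trans. Amer. Math. Soc. 291 (1985).

[Lü] H. Lü, *Non-uniqueness for nonlinear Fokker–Planck equations and their associated distribution-dependent SDEs*, arXiv:2606.31500.

[Os] A. Osękowski, *Sharp Martingale and Semimartingale Inequalities*, Birkhäuser, 2012.

[Pi] M. Pierre, *Uniqueness of the solutions of $u_t-\Delta\varphi(u)=0$ with initial datum a measure*, Nonlinear Anal. 6 (1982).

[RR] M. Rehmeier, M. Röckner, *On nonlinear Markov processes in the sense of McKean*, arXiv preprint, 2022.

[Šv] V. Šverák, *New examples of quasiconvex functions*, Arch. Rational Mech. Anal. 119 (1992).

[V1] J. L. Vázquez, *The Porous Medium Equation: Mathematical Theory*, Oxford University Press, 2007.

[V2] J. L. Vázquez, *Barenblatt solutions and asymptotic behaviour for a nonlinear fractional heat equation of porous medium type*, arXiv:1205.6332.
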